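\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pD}[1]{{}^pD^{\ge #1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Purity of the singular locus in relative dimension one}
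\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a morphism of relative dimension one from a normal scheme to a regular scheme is smooth as soon as it is smooth in codimension two. No flatness or properness is assumed, and the characteristic is arbitrary. This settles the remaining case of a question of de Jong. The main tool is a Lefschetz theorem for fibre products over a regular base which may be ramified.
\end{abstract}
\maketitle

\section{Introduction}
Let $f:X\to Y$ be a dominant morphism of finite type between integral Noetherian schemes, with $X$ normal and $Y$ regular. Write $r$ for the dimension of the generic fibre and $\Sing(f)\subset X$ for the closed set where $f$ is not smooth. The purity theorems of Zariski--Nagata and van der Waerden have a common generalization, due to Gabber.

\begin{theorem}[{\cite[0EA4]{sp}}]\label{thm:gabber}
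If $r=0$, every irreducible component of $\Sing(f)$ has codimension at most $1$.
\end{theorem}

For $r=0$ and $Y$ excellent, the inclusion $X-\Sing(f)\to X$ is even affine. This is \cite[0ECD]{sp} in equal characteristic and a recent theorem of Zelich \cite{zelich} in mixed characteristic. De Jong \cite{dJtalk} presented the affineness problem as part of a broader one.

\begin{question}[de Jong]\label{q}
Does $\Sing(f)$ always have codimension at most $r+1$?
\end{question}

The answer is yes when $X$ is a local complete intersection over $Y$, because $\Sing(f)$ is then determinantal; see Dolgachev \cite{dolgachev} and K\"allstr\"om \cite{kallstrom}. For general normal $X$, Koll\'ar showed that the answer is no for $r\ge2$ \cite[Part 3]{dJblog}. The case $r=1$ is discussed in \cite[Part 2]{dJblog}, and to our knowledge it has remained open. We settle it for every regular base (see Theorem~\ref{thm:final}).

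\begin{theorem}[Purity in relative dimension one]\label{thm:main}
If $r=1$, every irreducible component of $\Sing(f)$ has codimension at most $2$.
\end{theorem}

Thus Question~\ref{q} has a positive answer exactly for $r\le1$. Note that $X$ need not be Cohen--Macaulay and the fibres of $f$ may jump in dimension.

Isolated points of $\Sing(f)$ are excluded by compactifying and applying Moret-Bailly's theorem on proper curves \cite{MB}; we claim no novelty for that step. The difficulty is that $\Sing(f)$ may contain a whole component of a fibre. When $Y$ is smooth over a field, we will move this component off the fibre by perturbing $f$. A ramified regular local ring has no translations, so this cannot be done in general.

Instead we show that a section of $f$, obtained after a base change $T\to Y$, is a Cartier divisor. This is modelled on Grothendieck's parafactoriality theorem \cite[XI]{SGA2}, and it needs a Lefschetz theorem for $X\times_YT$ (Theorem~\ref{thm:lefschetz}). Over a field one would cut $X\times_YT$ out of $X\times T$ by $\dim Y$ equations. In mixed characteristic the product has one dimension too few, and we recover that dimension by thickening a resolution of $T$. The last step uses Bhatt's theorem on absolute integral closures \cite{bhatt}, in the spirit of \cite{zelich}.

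\section{Preliminaries}
In this section we treat isolated singular points and give a short proof of Theorem~\ref{thm:main} for smooth varieties $Y$.

\begin{definition}
A morphism $f:X\to Y$ of finite type between Noetherian schemes is a \emph{smooth curve in codimension $2$} if $Y$ is regular, $X$ is normal, and $f$ is smooth of relative dimension $1$ outside a closed subset of codimension at least $3$.
\end{definition}

Shrinking $X$ around a generic point of $\Sing(f)$, we see that Theorem~\ref{thm:main} amounts to the smoothness of all such morphisms.

\begin{lemma}\label{lem:cut}
Let $f:X\to Y$ be a smooth curve in codimension $2$.
\begin{enumerate}
\item[(i)] So is its base change along any flat map $Y'\to Y$ with $Y'$ regular and Noetherian.
\item[(ii)] Let $H=V(h)\subset Y$ be a regular divisor such that $\Sing(f)\cap X_H$ has codimension at least $4$ in $X$. Then the normalization $X_H'$ of $(X_H)_{\rm red}$ is a smooth curve in codimension $2$ over $H$. If it is smooth over $H$ at all points above $x\in X_H$, then $f$ is smooth at $x$.
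\end{enumerate}
\end{lemma}
\begin{proof}
(i): The fibres of $Y'\to Y$ are Cohen--Macaulay, so $X\times_YY'$ satisfies $(S_2)$. It is smooth over $Y'$ in codimension $2$, hence normal.

(ii): The first assertion is clear. Let $j$ denote the inclusion of the complement of $\Sing(f)$. Near $x$, the regularity of $X_H'$ gives $j_*j^*\cO_{X_H}=\cO_{X_H'}$ and $R^1j_*j^*\cO_{X_H}=0$. Hence $h$ acts surjectively on $R^1j_*j^*\cO_X$. This sheaf is coherent, since $X-\Sing(f)$ is regular and its complement has codimension at least $3$ \cite[VIII.2.3]{SGA2}. So it vanishes at $x$, and therefore $\cO_X/h=\cO_{X_H'}$ there. As $h$ is a nonzerodivisor on $X$, the local criterion of flatness shows that $f$ is flat, hence smooth, at $x$.
\end{proof}

\begin{theorem}[Moret-Bailly \cite{MB}]\label{thm:MB}
Let $Y$ be regular and $U\subset Y$ open with complement of codimension at least $2$. Every smooth proper curve over $U$ with geometrically connected fibres of genus at least $2$ extends to a smooth proper curve over $Y$.
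\end{theorem}

\begin{proposition}\label{prop:isolated}
Let $f:X\to Y$ be a smooth curve in codimension $2$. Then no generic point of $\Sing(f)$ is closed in its fibre.
\end{proposition}
\begin{proof}
Let $x$ be such a point. By Lemma~\ref{lem:cut} (i) we may assume that $Y=\Spec A$, with $A$ complete local with algebraically closed residue field, that $x$ lies in the closed fibre $X_0$, and that $\Sing(f)=\{x\}$. The dimension formula gives $\dim A=\dim\cO_{X,x}-1\ge2$, and $X_0$ is a curve which is smooth away from $x$. We may take $X$ affine, with all components of $X_0$ passing through $x$.

Let $C\supset X_0$ be the compactification which is smooth away from $x$. The smooth affine curve $C-\{x\}$ has a smooth formal lift over $A$. Smooth formal lifts of the affine curve $X_0-\{x\}$ are unique, so we can glue this lift to the completion of $X$ along $X_0$. An ample line bundle on $C$ lifts, as $\dim C=1$. By Grothendieck's existence theorem, the glued formal scheme comes from a projective $A$-scheme $\bar X$.

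The schemes $\bar X$ and $X$ have the same complete local ring at $x$. Flatness over $A$ and the number of generators of $\Omega^1_{-/A}$ at generizations of $x$ can be read off from this ring. So $\bar X$ is normal, and $\bar X-\{x\}$ is smooth of relative dimension $1$ over $A$. Since $\bar X$ is connected and has a section, its fibres are geometrically connected.

Fix a prime $\ell$ invertible in $A$ and a sufficiently ample line bundle $L$. Choose a section of $L^{\ell}$ whose zeros on $C$ are simple and different from $x$, and let $\bar X'\to\bar X$ be the associated cyclic cover. It is \'etale over $x$. Over the punctured spectrum $U$ of $A$, it is a smooth curve with geometrically connected fibres of genus at least $2$. By Theorem~\ref{thm:MB}, $\bar X'_U$ extends to a smooth proper curve $\bar X''$ over $A$. The pullback of $L$ to $\bar X'_U$ extends to the regular scheme $\bar X''$, where it has positive degree on the fibres and so is ample. The closed fibres of the normal schemes $\bar X'$ and $\bar X''$ have codimension at least $2$, so the two section rings of $L$ agree. Hence $\bar X'\simeq\bar X''$ and $f$ is smooth at $x$, a contradiction.
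\end{proof}

The next result is not needed later, but its proof is much shorter than that of the general case.

\begin{theorem}
Theorem~\ref{thm:main} holds if $Y$ is smooth over a field $k$.
\end{theorem}
\begin{proof}
Using \'etale coordinates, we may assume $f=(f_1,\dots,f_d):X\to\bA^d_k$. Suppose that $\Sigma=\Sing(f)$ is irreducible of codimension at least $3$, with generic point $x$. Put $e=\dim\Sigma\le d-2$. After shrinking $X$, choose functions $t_1,\dots,t_d$ whose first $e$ members give a transcendence basis of $k(x)$. Consider
\[F=(f_1+\epsilon t_1,\dots,f_d+\epsilon t_d,\epsilon):X\times\bA^1\to\bA^d\times\bA^1.\]
On the smooth variety $(X-\Sigma)\times\bA^1$, the set $\Sing(F)$ is locally defined by the maximal minors of a $d\times(d+1)$ matrix, so its components have codimension at most $2$. It does not meet $\epsilon=0$ there. The closure of such a component therefore meets $X\times\{0\}$ in a set which lies in $\Sigma$ and whose components have codimension at most $2$. This set must be empty. Thus $\Sing(F)\subset\Sigma\times\bA^1$ near the generic point $x'$ of $\Sigma\times\bA^1$.

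The elements $t_i+\epsilon^{-1}f_i$ of $k(x')$, for $i\le e$, are algebraically independent over $k(\epsilon)$, as one sees at $\epsilon=\infty$. So $x'$ is closed in its fibre, and $F$ is smooth at $x'$ by Proposition~\ref{prop:isolated}. Then $X$ is smooth over $k$ at $x$, and the bound on maximal minors applies to $f$ itself. This is a contradiction.
\end{proof}

\section{A Lefschetz theorem in mixed characteristic}
Let $k=\bar{\mathbb F}_p$ and $W=W(k)$, and fix a prime $\ell\ne p$. Schemes in this section are separated and of finite type over $W$, but not necessarily flat over $W$.

For a $k$-scheme, $\pD m$ consists of the constructible $\Ql$-complexes whose costalk at each point $\zeta$ lies in degrees $\ge m-\dim\overline{\{\zeta\}}$. It is preserved by $Rg_*$ for $g$ quasi-finite and by $Rg_!$ for $g$ affine. A proper map with fibres of dimension at most $e$ sends it into $\pD{m-e}$ \cite[4.1, 4.2]{BBD}. We also use the following consequence of Gabber's absolute purity, duality and affine Lefschetz theorems \cite[XV--XVII]{ILO}.
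\begin{enumerate}
\item[(G)] Let $j:U\to B$ be a dense open immersion with $U$ regular. Let $F\subset B$ be a $k$-scheme which is the support of a Cartier divisor, and suppose $B$ is equidimensional of dimension $m$ at the closed points of $F$. Then $(Rj_*\Ql)|_F\in\pD{m-1}$.
\end{enumerate}

Let $Y$ be regular and affine, let $y\in Y(k)$, and put $d=\dim\cO_{Y,y}$. For a $Y$-scheme $Z$ we write
\[\cL_Z=(Rj_*\Ql)|_{Z_y},\qquad j:Z-Z_y\to Z.\]

\begin{theorem}\label{thm:lefschetz}
Assume $p\in\fm_y^2$. Let $X$ and $T$ be normal integral affine $Y$-schemes such that $X-X_y$ and $T-T_y$ are regular and nonempty. Suppose that $X$ has dimension $n$ at the closed points of $X_y$, and that $T_y$ is a single point $t$ with $\dim\cO_{T,t}=3$. Then there are a complex $\Gamma$ of $\Ql$-vector spaces in degrees $\ge0$, with $H^0(\Gamma)=\Ql$, and a map
\[\cL_X\otimes\Gamma\to\cL_{X\times_YT}\]
of complexes on $X_y$, which sends $1$ to $1$ and whose fibre lies in $\pD{n+3-d}$.
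\end{theorem}

We will pass from one side to the other through a family of shrinking tubes. Let $B$ be a scheme, $S$ an effective $\mathbb Q$-Cartier divisor on it, and $\fa\subset\cO_B$ an ideal. For a positive rational number $\nu$ and a sufficiently divisible $m$, put
\[B_\nu=\Spec_B\cO_B[\fa^m\cO_B(m\nu S)].\]
This contains $B-S$ as an open subset, whose inclusion we denote by $j$. Let $F_\nu\subset B_\nu$ be the reduced preimage of $S$, and let $F_\nu^0\subset F_\nu$ be the zero set of $\fa^m\cO_B(m\nu S)$. In terms of valuations centred on $S$, these are the tubes $|\fa|\le|S|^\nu$ and $|\fa|<|S|^\nu$.

For a complex $\cF$ on $B-S$, let $\Psi_{\ge\nu}$ and $\Psi_{>\nu}$ be the direct images on $S$ of $(Rj_*\cF)|_{F_\nu}$ and $(Rj_*\cF)|_{F^0_\nu}$. Let $\Psi_\infty=(Rj_*(\cF|_{V(\fa)-S}))|_S$. Restriction gives maps
\[\Psi_{\ge\nu}\to\Psi_{>\nu}\to\Psi_{\ge\nu'}\to\Psi_\infty\qquad(\nu<\nu').\]
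By proper base change these functors of $\cF$ commute with proper direct images in $B$. For the same reason, they can be computed on any proper modification of $B_\nu$ that is an isomorphism away from $S$.

\begin{lemma}\label{lem:tame}
Suppose $\cF$ is the derived direct image of $\Ql$ from a regular open subset $U\subset B-S$. Then there are rational numbers $1=\nu_0<\dots<\nu_e$ such that the maps $\Psi_{>\nu_i}\to\Psi_{\ge\nu_{i+1}}$ for $i<e$, and $\Psi_{>\nu_e}\to\Psi_\infty$, are isomorphisms.
\end{lemma}
\begin{proof}
We may assume that $B$ is integral and $\fa\ne0$. By \cite{dJalt} there is a regular projective alteration of $B$ on which $\fa$ is invertible, and on which $V(\fa)$ and the complement of $U$ are unions of components of a strict normal crossings divisor $\partial$. Call $\ord(\fa)/\ord(S)\in[0,\infty]$ the \emph{slope} of a component of $\partial$; it is undefined if both orders vanish. Choose the $\nu_i$ to include all finite slopes $\ge1$.

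Cut the cone complex of $\partial$ along the hyperplanes $\ord(\fa)=\nu_i\ord(S)$, and triangulate without adding further rays. This defines a log regular modification \cite{kato} whose new slopes are among the $\nu_i$. On it, no component of slope $>\nu_i$ meets one of slope $<\nu_i$. As $U$ is regular, the trace map makes $\cF$ a direct summand of the direct image of the corresponding complex upstairs. We may therefore replace $B$ by this log regular scheme.

Fix $i$, and let $\partial^+$ and $\partial^-$ be the unions of the components of slope $>\nu_i$ and $\le\nu_i$. We claim:
\begin{enumerate}
\item[$(*)$] the complex $(Rj_*\cF)|_{\partial^+}$ has zero $!$-restriction to $\partial^+\cap\partial^-$.
\end{enumerate}
The cones are simplicial, so locally $B$ has a finite Kummer cover which is regular with normal crossings boundary. Since $B$ is normal, $\Ql$ is a summand of its direct image from this cover. So for $(*)$ we may assume $B$ regular. Let $\Delta$ be an intersection of components of $\partial^+$. By absolute purity, $(Rj_*\cF)|_\Delta$ is locally an iterated extension of shifts of the direct image of $\Ql$ from $\Delta^\circ$, where $\Delta^\circ$ is the complement in $\Delta$ of those components of $B-U$ that do not contain $\Delta$. This open set misses $\partial^-$, and $(*)$ follows by Mayer--Vietoris.

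Now $F^0_{\nu_i}=S\cap\partial^+$. If $i<e$, then $F_{\nu_{i+1}}=(S\cap\partial^+)-\partial^-$. Moreover $\partial^+\subset S$ near $\partial^-$, because components of infinite slope miss $\partial^-$. If $i=e$, then $\partial^-=S$ and $\partial^+-S=V(\fa)-S$. In both cases $(*)$ gives the assertion.
\end{proof}

We now construct the scheme $B$ for Theorem~\ref{thm:lefschetz}, shrinking $Y$ around $y$ when needed. A regular system of parameters $z=(z_1,\dots,z_d)$ at $y$ embeds $Y$ as a hypersurface in a scheme $P$ \'etale over $\bA^d_W$. Since $p\in\fm_y^2$, we can take its equation to be
\[\xi=p-g,\qquad g\in(z)^2.\]

By resolution and principalization in dimension three \cite{CP08,CP19}, in the projective form of \cite{KW}, there is a blow-up $\tilde T\to T$ of a subscheme supported at $t$ such that $\tilde T$ is regular and $\fm_y\cO_{\tilde T}=\cO(-\sum a_iE_i)$. Here $E=\bigcup E_i$ is a connected strict normal crossings divisor and $a_i\ge1$. The divisor $-\sum a_iE_i$ is relatively nef, and some divisor supported on $E$ is relatively ample. Perturbing $\frac23\sum a_iE_i$, we find a $\mathbb Q$-divisor
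\[H=\sum h_iE_i,\qquad \tfrac12<h_i<a_i,\qquad -H|_E\text{ ample}.\]

Embed $\tilde T$ as a closed subscheme of a smooth $P$-scheme $P'$, with ideal $J$. Both $\tilde T$ and $P'\times_PY$ are regular, so $J$ is locally generated by a regular sequence $\xi,J_1,\dots,J_c$. Put
\[D=\Spec_{P'}\cO_{P'}[J/\xi].\]
Locally $D$ is given by the equations $J_i=\xi\alpha_i$ in new variables $\alpha_i$. Thus $T'=D\times_PY$ is an $\bA^c$-bundle over $\tilde T$, and it is a regular divisor in $D$. Let $E'\subset T'$ be the preimage of $E$, and write $z'$ for the pullback of $z$ to $D$.

At a closed point of $E'$ we have $p\equiv\xi$ modulo the square of the maximal ideal. So $D$ is smooth over $W$ along $E'$, of relative dimension $3+c$, and we replace it by its smooth locus. Let $\fe_i\subset\cO_D$ be the ideal of the preimage of $E_i$. If $w_i$ lifts a local equation of $E_i$, then near $E'$
\begin{equation}\label{eq:ideals}
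\fe_i=(w_i,\xi)=(w_i,p),\qquad (z',\xi)=\Big(\prod w_i^{a_i},\xi\Big).
\end{equation}
The $w_i$ vanishing at a given closed point of $E'$ are part of a system of \'etale coordinates on $D$ over $W$.

On $X\times_WD$ put $\delta_i=z_i-z_i'$ and $\fd=(\delta_1,\dots,\delta_d)$. We work in a neighbourhood of $X_y\times E'$ in which $\fd$ is the pullback of the ideal of the diagonal of $P$. There $V(\fd)=X\times_YT'$. Since $p=g$ on $X$, the function $\xi$ coming from $D$ equals $g\otimes1-1\otimes g$. As $g\in(z)^2$, this gives the essential relation
\begin{equation}\label{eq:small}
\xi\in(z,z')\cdot\fd.
\end{equation}

Let $B$ be the blow-up of $X\times_WD$ along $\prod\fe_i$. Let $S=\sum h_iS_i$, where $S_i$ is the Cartier divisor defined by $\fe_i$. Let $\cF$ be the derived direct image of $\Ql$ from the regular open subset $((X-X_y)\times_WD)-S$. By smooth base change, $\cF$ is pulled back from $X$. Unless stated otherwise, tubes are formed with $\fa=\fd$.

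\begin{lemma}\label{lem:val}
Suppose a valuation centred on $S$ satisfies $|\fd|\le|S|$ or $|z|\le|S|$. Then $|z'|<|S|$, and $|\xi|<|w_i|$ for all $i$.
\end{lemma}
\begin{proof}
We have $|S|=\prod|\fe_i|^{h_i}<1$ and $|\xi|<1$. Since $a_i>h_i$, we also have $\prod|w_i|^{a_i}<|S|$. By \eqref{eq:ideals} and \eqref{eq:small}, $|\xi|\le\max(|S|,|\xi|)^2$, so $|\xi|\le|S|^2$. Hence $|z'|<|S|$. Since $2h_i>1$, we get $|\xi|<|\fe_i|=\max(|w_i|,|\xi|)$.
\end{proof}

\begin{proposition}\label{prop:morse}
For $\nu\ge1$, the direct image on $X_y$ of the fibre of $\Psi_{\ge\nu}\to\Psi_{>\nu}$ lies in $\pD{n+3-d}$.
\end{proposition}
\begin{proof}
The scheme $F_\nu$ lies over $X_y\times E'$. By Lemma~\ref{lem:val}, the functions $\xi/w_i$ are regular near $F_\nu$ and vanish on it. So $\cO(m\nu S)|_{F_\nu}$ is the pullback of $\cO_E(m\nu H)$. The monomials of degree $m$ in the $\delta_i$ therefore define a map
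\[q:F_\nu\to\mathbb V=X_y\times\Spec_E\bigoplus_{i\ge0}\Sym^{im}(k^d)\otimes\cO_E(im\nu H),\]
and $F_\nu^0$ is the preimage of the zero section. Put $\cC=Rq_*((Rj_*\cF)|_{F_\nu})$.

We first show that $\cC\in\pD{n+2}$, and that its formation commutes with restriction to the zero section. This is local on $E$, so we may use the coordinates $\alpha_i$. The subscheme $Q=V(\alpha_1,\dots,\alpha_c)$ of $D$ satisfies $Q\cap T'=\tilde T$, and near $E$ it is smooth over $W$ of relative dimension $3$. By smoothness, the projection $T'\to\tilde T$ extends to a map $\rho:D^\sharp\to Q$ from an \'etale neighbourhood $D^\sharp$ of $T'$ in $D$. The map $(\rho,\alpha):D^\sharp\to Q\times\bA^c$ is \'etale near $E'$ and identifies $E'$ with $E\times\bA^c$. The ideals $(\xi)$ and $\fe_i$ are pulled back from $Q$ along $\rho$.

The map $\rho$ need not be a map over $P$, but $\rho^*z'\equiv z'\pmod\xi$. By \eqref{eq:small},
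\[z_i-\rho^*z_i'\equiv\delta_i\pmod{(z,z')\fd}.\]
So the elements $z_i-\rho^*z_i'$ also generate $\fd$ near $X_y\times E'$, and they define the same map $q$. Write $F_\nu^Q$ for the tube constructed from $X\times_WQ$. We conclude that $F_\nu=F^Q_\nu\times\bA^c$, that $q$ factors through $F_\nu^Q$, and that $(Rj_*\cF)|_{F_\nu}$ is the pullback of the corresponding complex on $F_\nu^Q$. That complex lies in $\pD{n+2}$ by (G), because $X\times_WQ$ has dimension $n+3$. Finally, $F^Q_\nu\to\mathbb V$ is a closed immersion, since the $\xi/w_i$ vanish on $F_\nu^Q$. Both assertions follow by homotopy invariance.

Let $G\subset\mathbb V$ be the complement of the zero section. We must bound the direct image on $X_y$ of the extension by zero of $\cC|_G$ to $\mathbb V$. Now $G$ is a $\mathbb G_m$-bundle over $X_y\times E\times\bP^{d-1}$. Complete it to a $\bP^1$-bundle, whose zero section lies over the zero section of $\mathbb V$. Our complex is the direct image of $\cC|_G$, extended by $!$ along the zero section and by $*$ along the section at infinity.

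The conormal bundle of the section at infinity is $\cO_E(-m\nu H)$ in the direction of $E$, and this is ample. In the complement of the zero section, we can therefore contract the section at infinity to $X_y\times\bP^{d-1}$. We obtain an open immersion $\iota:G\to\bar G$ and an \emph{affine} map $\pi:\bar G\to X_y\times\bP^{d-1}$. Our complex is the direct image on $X_y$ of $R\pi_!R\iota_*(\cC|_G)$. The latter lies in $\pD{n+2}$, and pushing forward along $\bP^{d-1}$ loses at most $d-1$.
\end{proof}

\begin{proposition}\label{prop:outer}
The direct image of $\Psi_{>1}$ on $X_y$ is $\cL_X\otimes\Gamma$, with $\Gamma$ as in Theorem~\ref{thm:lefschetz}.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:val}, the conditions $|\fd|<|S|$ and $|z|<|S|$ are equivalent. Computing on a common modification, we see that $\Psi_{>1}$ is unchanged if we replace $\fd$ by $(z)$. We do so, and claim that $\Psi_{>1}\to\Psi_\infty$ is then an isomorphism.

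This is \'etale local on $D$. Write $w^{mh}=\prod w_i^{mh_i}$. By Lemma~\ref{lem:val}, the condition $|z|<|S|$ is also equivalent to $|z|^m<|w^{mh}|$. We may thus compute on
\[\mathcal B=\Spec\cO_{X\times\bA^{3+c}}[(z)^m/w^{mh}],\]
where the $w_i$ are among the coordinates. Let $\mathcal B^+$ be the zero set of $(z)^m/w^{mh}$; topologically it is $X_y\times\bA^{3+c}$. The claim says that $(Rj_*\cF)|_{\mathcal B^+}$ has zero $!$-restriction to $\prod w_i=0$.

Consider the stratum where exactly the $w_i$ with $i\in I$ vanish, for some $I\ne\emptyset$, and invert the other $w_i$. Let $\mathbb G_m$ act on $\mathcal B$ by scaling the $w_i$ with $i\in I$. The complex $Rj_*\cF$ is equivariant. The attractor is $\mathcal B^+$, the repeller is $V(w_i:i\in I)$, and the fixed locus is our stratum of $\mathcal B^+$. Braden's theorem \cite{braden,richarz} identifies the $!$-restriction to the fixed locus of the $*$-restriction to the attractor with the $*$-restriction to the fixed locus of the $!$-restriction to the repeller. The latter is zero, because the repeller misses the image of $j$. This proves the claim.

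Finally, $V(z)=X_y\times_kD_k$. By the K\"unneth formula, the direct image of $\Psi_\infty$ is $\cL_X\otimes\Gamma$ with $\Gamma=R\Gamma(E',(Rj'_*\Ql)|_{E'})$, where $j':D_k-E'\to D_k$. We have $H^0(\Gamma)=\Ql$, as $D_k$ is smooth and $E'$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
Take the direct image on $X_y$ of $\Psi_{>1}\to\Psi_\infty$, for the ideal $\fd$. Its source is given by Proposition~\ref{prop:outer}. Its target is $\cL_{X\times_YT}$, because $V(\fd)=X\times_YT'$, the map $T'\to\tilde T$ is an $\bA^c$-bundle, and $\tilde T\to T$ is proper and an isomorphism away from $t$. By Lemma~\ref{lem:tame}, its fibre is a finite iterated extension of the complexes bounded in Proposition~\ref{prop:morse}.
\end{proof}

\section{Purity of the singular locus}
We keep $k$ and $W$ as above. We need two further results.

\begin{theorem}[Witaszek \cite{witaszek}]\label{thm:wit}
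Let $Z'\to Z$ be a proper morphism to an excellent scheme. A line bundle on $Z'$ is relatively semiample if it is so over $Z_{\mathbb Q}$ and its restriction to each fibre of positive characteristic is semiample.
\end{theorem}

\begin{theorem}[Bhatt \cite{bhatt}, Hochster--Huneke \cite{HH}]\label{thm:bhatt}
Let $(A,\fm)$ be an excellent regular local ring with $p\in\fm$, and let $A^+$ be its absolute integral closure. The $\fm$-adic completion of $A^+$ is faithfully flat over $A$.
\end{theorem}

\begin{proposition}\label{prop:vertical}
Let $f:X\to Y$ be a smooth curve in codimension $2$, with $Y$ of finite type over $W$. Let $y\in Y(k)$ satisfy $p\in\fm_y^2$ and $d=\dim\cO_{Y,y}\ge3$. Then no component of $\Sing(f)$ of codimension $3$ is contained in $X_y$.
\end{proposition}
\begin{proof}
Such a component has dimension $d-2\ge1$. It is a component of $X_y$, since the rest of $X_y$ is a curve away from $\Sing(f)$. Let $x$ be a general closed point on it. After shrinking, we may assume the following.
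\begin{itemize}
\item $X$ and $Y$ are affine and integral.
\item $\Sing(f)=X_y$ as sets, and $(X_y)_{\rm red}$ is smooth and irreducible.
\item The cohomology sheaves of $\cL_X$ are lisse.
\item $\operatorname{depth}\cO_{X,x}\ge2+\dim X_y\ge3$ \cite[6.10.6]{EGA}.
\end{itemize}
By the local Bertini theorem \cite{flenner,trivedi}, there are $d-2$ elements of $\cO_{X,x}$ which form a system of parameters on $X_y$ and cut out a regular subscheme of the punctured spectrum. Normalizing a component of their zero set and shrinking, we obtain a map $(T,t)\to(X,x)$ with $T$ as in Theorem~\ref{thm:lefschetz}. Let $Z$ be the henselization of $X\times_YT$ at $o=(x,t)$. Let $\sigma\subset Z$ be the graph of $T\to X$. It is a Cartier divisor on $Z-\{o\}$, and it meets $Z_y$ only at $o$.

\smallskip
\emph{Step 1: local cohomology of $Z$.} The $!$-restriction of $\Ql$ from $Z$ to $Z_y$ is the fibre of the composite
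\[\Ql\to\cL_X\otimes\Gamma\to\cL_{X\times_YT}.\]
Since $X$ is normal, the fibre of the first map is lisse and lies in degrees $\ge2$. Its costalk at $o$ thus lies in degrees $\ge2+2\dim X_y\ge4$. The fibre of the second map lies in $\pD4$, by Theorem~\ref{thm:lefschetz} with $n=d+1$. We obtain:
\begin{enumerate}
\item[(a)] $H^2(Z-\{o\},\Ql)=H^3_{\{o\}}(Z,\Ql)=0$.
\item[(b)] If $\Sigma\subset Z_y$ is closed of dimension at most $1$, then $H^1_\Sigma(Z,\Ql)=0$, so $Z-\Sigma$ is connected.
\end{enumerate}

\smallskip
\emph{Step 2: a multiple of $\sigma$ is principal.} Let $Z_1$ be the irreducible component of $Z$ containing $\sigma$, and $Z_1^{\rm n}$ its normalization. By \cite{dJalt} there is a regular projective alteration $Z'\to Z_1$. Extend the pullback of $\cO(\sigma)|_{Z-\{o\}}$ to a line bundle $L$ on $Z'$.

By (a) and absolute purity, $c_1(L)$ is a $\Ql$-linear combination of classes of divisors contained in the closed fibre of $Z'$. Intersection numbers with curves in that fibre are integers, so the resulting linear equations also have a rational solution. Hence some $L'=L^b(-\Theta)$, with $b>0$ and $\Theta$ supported in the closed fibre, is numerically trivial on that fibre. The fibre is projective over $\bar{\mathbb F}_p$, so $L'$ is torsion on it. Over $Z-\{o\}$ the bundle $L'$ is a pullback. By Theorem~\ref{thm:wit} it is relatively semiample, and being numerically trivial it is torsion.

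A multiple of the pullback of $\sigma$ is therefore principal away from the closed fibre. Taking norms, we find a function $\varphi$ on $Z_1^{\rm n}$ with divisor $q\sigma$, for some $q\ge2$.

The preimage of $Z_y$ in $Z_1^{\rm n}$ meets $V(\varphi)$ only at the closed point. So $\Sigma=Z_1\cap Z_y$ has dimension at most $1$. Since $Z-Z_y$ is regular, $Z_1-\Sigma$ is open and closed in $Z-\Sigma$. By (b), $Z=Z_1$ as sets. In particular $\dim X_y=1$ and $d=3$.

\smallskip
\emph{Step 3: $\sigma$ becomes principal.} Let $(A,\fm)$, $(R,\fn)$ and $A_1$ be the henselian local rings of $Y$, $X$ and $T$ at $y$, $x$ and $t$. Since $d=3$, the ring $A_1$ is a finite extension of $A$, and $Z=\Spec(R\otimes_AA_1)$. Embed $A_1$ in $A^+$, and let $C$ be the $\fm$-adic completion of $A^+$. Let $R_C$ be the localization of $R\otimes_AC$ at its unique prime over $\fn$. By Theorem~\ref{thm:bhatt} and flat base change,
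\[H^i_{\fm}(C)=0\ \ (i\le2),\qquad H^i_{\fn}(R_C)=0\ \ (i\le2),\qquad H^i_{\fm}(R_C)=0\ \ (i\le1).\]
Let $U$ and $V$ be the punctured spectra of the local rings $C$ and $R_C$. The first two statements say that $H^0(\cO_U)=C$, $H^0(\cO_V)=R_C$ and $H^1(\cO_U)=H^1(\cO_V)=0$. By the third, functions on $Z-Z_y$ define elements of $R_C$. So $\Spec R_C\to Z$ factors through $Z_1^{\rm n}$, and $\varphi\in R_C$.

The section $\sigma$ gives a surjection $R_C\to C$. Its kernel $I$ satisfies $I=H^0(V,I)$. On $V$ it is invertible, and $I^q=(\varphi)$. The conormal bundle of $\sigma$ on the punctured spectrum of $A_1$ is $q$-torsion, so it becomes trivial over a finite extension of $A_1$ inside $A^+$. Therefore $I^i/I^{i+1}\simeq\cO_U$ on $V$ for all $i$.

As $H^1(\cO_U)=0$, a generator of $I/I^2$ on $U$ lifts to a section of $I/I^q$. As $H^1(V,I^q)\simeq H^1(\cO_V)=0$, it lifts further to some $u\in I$. The element $u^q/\varphi\in H^0(\cO_V)=R_C$ is invertible on $U$. So its image in $C$ is a unit, and it is itself a unit. Thus $u$ generates $I$ on $V$, and taking sections gives $I=uR_C$.

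It follows that $\Omega^1_{X/Y}\otimes C=I/I^2$ is cyclic. Hence $\Omega^1_{X/Y,x}$ is generated by a single differential $d\tau$. The map $(f,\tau):X\to\bA^1_Y$ is then unramified at $x$. It is dominant with normal target, so it is \'etale at $x$ \cite[18.10.1]{EGA}. This contradicts $x\in\Sing(f)$.
\end{proof}

We can now prove Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:final}
Every smooth curve in codimension $2$ is smooth.
\end{theorem}
\begin{proof}
First let $Y$ be of finite type over $W$. We show that $\Sing(f)$ has no $k$-point. Among all counterexamples $(f,x)$, choose one for which $d=\dim\cO_{Y,y}$ is minimal, where $y=f(x)$. Note that $d\ge2$. If $p\notin\fm_y^2$, then $Y[\sqrt p]$ is regular near $y$. By Lemma~\ref{lem:cut} (i) we may therefore assume $p\in\fm_y^2$.

By Lemma~\ref{lem:cut} (ii) and minimality, every $h\in\fm_y-\fm_y^2$ vanishes on some codimension $3$ component of $\Sing(f)$ through $x$. By prime avoidance, one such component lies in $X_y$. It has dimension $d-2$. This contradicts Proposition~\ref{prop:isolated} if $d=2$, and Proposition~\ref{prop:vertical} if $d\ge3$.

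Next let $Y$ be of finite type over $\mathbb Z$. If $\Sing(f)$ is nonempty, it has a point with finite residue field, say of characteristic $p$. Base change along the regular map $\mathbb Z\to W$ returns us to the first case.

In general, suppose $x$ is a generic point of $\Sigma=\Sing(f)$. We may assume that $Y$ is local of dimension $d$ with closed point $f(x)$, that $X$ is affine and integral, and that $\Sigma=\overline{\{x\}}$. Then $\Sigma$ lies in the closed fibre, and $\dim\Sigma\le d-2$ by the dimension formula.

By Popescu \cite{popescu}, every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. So there is a map $Y\to Y_1$ to a regular integral scheme of finite type over $\mathbb Z$, with a model $\Sigma_1\subset X_1$ of $\Sigma\subset X$ over $Y_1$, such that:
\begin{itemize}
\item a regular system of parameters of $Y$ comes from functions on $Y_1$ which cut out a subscheme of codimension $d$ and vanish on $\Sigma_1$;
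\item the fibres of $\Sigma_1\to Y_1$ have dimension at most $d-2$;
\item $X_1-\Sigma_1$ is smooth of relative dimension $1$ over $Y_1$.
\end{itemize}
Let $X_1'$ be the normalization of the closure of $X_1-\Sigma_1$. By the dimension formula, its points above $\Sigma_1$ have codimension at least $d+1-(d-2)=3$. So $X_1'\to Y_1$ is a smooth curve in codimension $2$, and it is smooth by the previous case. Then $X_1'\times_{Y_1}Y$ is smooth over $Y$, finite over $X$, and isomorphic to $X$ away from the closed fibre. Since $X$ is normal, the two are isomorphic. Thus $f$ is smooth at $x$, a contradiction.
\end{proof}

\begin{remark}
In view of \cite{zelich}, one might hope that for $r=1$ the inclusion $X-\Sing(f)\to X$ has cohomological dimension at most $1$. This fails over any field. Let $X$ be the variety of $2\times3$ matrices $(u_ib_j)$ of rank at most $1$. Let $f=(\lambda_j(u)b_j)_j:X\to\bA^3$, where $\lambda_1,\lambda_2,\lambda_3$ are pairwise independent linear forms. Then $\Sing(f)$ is the union of the three planes $\lambda_j(u)=b_j=0$. Fixing a general $u$, after extending the field if necessary, gives a closed copy of $\bA^3$ in $X$ which meets $\Sing(f)$ only at the origin. Its punctured space has $H^2(\cO)\ne0$.
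\end{remark}

\end{document}
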